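# Effective equidistribution along degenerating tori and averages of Gan–Gross–Prasad periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(\mathbf G,\mathbf H)$ be an anisotropic orthogonal or unitary Gan–Gross–Prasad pair of arbitrary rank. Using Ratner's theorem, Nelson and Venkatesh showed that the branching coefficients of a fixed automorphic representation of $\mathbf G$ have mean $1/2+o(1)$ over large spectral families on $\mathbf H$. They raised the problem of making this effective. We prove their formula with a power saving error term, uniformly in the representation of $\mathbf G$. We also obtain the subconvex bound that they anticipated, which is new for orthogonal groups.

**Contents**

1. Introduction
2. Notation and preliminaries
3. Lie theoretic estimates near a regular nilpotent element
4. Effective equidistribution of regular centralizers
5. Effective equidistribution inside an automorphic representation
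6. Effective averages of branching coefficients

## 1. Introduction

### 1.1. Main results

Let $F$ be a number field with adele ring $\mathbb A$. Let $W$ be a nondegenerate hyperplane in a quadratic or hermitian space $V$, and let $(\mathbf G,\mathbf H)$ be
$$(\mathrm{SO}(V),\mathrm{SO}(W))\ \text{ with }\dim W\ge3,\qquad\text{or}\qquad(\mathrm U(V),\mathrm U(W))\ \text{ with }\dim W\ge1 .$$
We assume that $\mathbf G$ is anisotropic. Then $[\mathbf G]=\mathbf G(F)\backslash\mathbf G(\mathbb A)$ and $[\mathbf H]$ are compact, and each has Tamagawa measure $2$. Fix an archimedean place $\mathfrak q$ and put $G=\mathbf G(F_{\mathfrak q})$, $H=\mathbf H(F_{\mathfrak q})$. We assume that $G$ is quasi-split and that $\mathbf G$ is compact at the other archimedean places.

Fix a finite set of places $R$, containing the archimedean ones, outside which the pair is unramified. Put $R'=R\smallsetminus\{\mathfrak q\}$. We factor the Tamagawa measure of $\mathbf H$ so that the hyperspecial subgroups outside $R$ have volume one.

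Throughout, $\Pi\subset L^2([\mathbf G])$ is irreducible and unramified outside $R$, and its components at $R'$ are tempered and fixed. The component $\pi=\Pi_{\mathfrak q}$ is tempered and generic, and it may vary. The letter $\Sigma$ runs over a fixed orthogonal decomposition of $L^2([\mathbf H])$ into irreducibles, and $\sigma=\Sigma_{\mathfrak q}$.

If $P\subset R$ and $\Sigma_P$ is tempered, then for smooth $\phi\in\Pi_P$ we put
$$\mathcal H_{\Sigma_P}(\phi)=\sum_u\int_{\mathbf H(F_P)}\langle s\phi,\phi\rangle\langle u,su\rangle\,ds,$$
where $u$ runs over an orthonormal basis of $\Sigma_P$. Suppose that $\Sigma$ is unramified outside $R$ and tempered at $R$, and that $\mathcal H_{\Sigma_R}\neq0$. By multiplicity one there is a *branching coefficient* $\mathcal L(\Pi,\Sigma)\ge0$ such that
$$\|\mathrm{pr}_\Sigma(\phi|_{[\mathbf H]})\|^2=\mathcal L(\Pi,\Sigma)\,\mathcal H_{\Sigma_R}(\phi)$$
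for all smooth $\phi\in\Pi$ that are spherical outside $R$; see [NV21].

Let $\mathfrak c_G$ be the real affine space whose coordinates are homogeneous generators of the invariant polynomials on $\mathfrak g^*$. Write $\xi\mapsto[\xi]$ for the map $\mathfrak g^*\to\mathfrak c_G$. Dilations of $\mathfrak g^*$ descend to $\mathfrak c_G$. The *eigenvalues* of $\lambda=[\xi]$ are those of $\xi$ in the standard representation, with one zero omitted for odd orthogonal groups, and $|\lambda|$ is their largest modulus.

A tempered $\pi$ has a Kirillov orbit $\mathcal O_\pi\subset\mathfrak g^*$, and $\lambda_\pi=[\mathcal O_\pi]$ is its infinitesimal character. We use the same notation for $H$, and we write
$$\xi_H=\xi|_{\mathfrak h},\qquad\mathcal O_{\pi,\sigma}=\{\xi\in\mathcal O_\pi:\xi_H\in\mathcal O_\sigma\},\qquad d=\tfrac12(\dim G-\dim\mathfrak c_G).$$
We express distinction at $\mathfrak q$ by the condition $\mathcal O_{\pi,\sigma}\ne\varnothing$, called orbit-distinction in [NV21, Nel23].

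We now define the family. Fix a compact convex set $\Omega\subset\mathfrak c_H$ with nonempty interior, whose points have nonzero discriminant and no zero eigenvalue. For each finite $v\in R'$, fix an irreducible $\mathbf H(F_v)$-subrepresentation $\sigma_v$ of the smooth vectors of $\Pi_v$, with compactly supported matrix coefficients. If $\mathbf H(F_v)$ has compact center, any distinguished supercuspidal will do. For $h>0$, let $\mathcal F_h$ be the set of $\Sigma$ that are unramified outside $R$ and satisfy:

- $\sigma$ is tempered, $h\lambda_\sigma\in\Omega$ and $\mathcal O_{\pi,\sigma}\neq\varnothing$;
- $\Sigma_v\cong\sigma_v$ for finite $v\in R'$;
- $\Sigma_v$ occurs in $\Pi_v$ for archimedean $v\in R'$.

This family is empty unless
$$[\xi_H]\in\Omega\quad\text{for some }\xi\in h\mathcal O_\pi.\tag{1.1}$$

**Theorem 1.1.** *There exists $\kappa>0$ with the following property. Suppose that $\epsilon:=h(1+|\lambda_\pi|)$ is sufficiently small and that (1.1) holds. Then $\#\mathcal F_h\asymp h^{-d}$ and*
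$$\frac1{\#\mathcal F_h}\sum_{\Sigma\in\mathcal F_h}\mathcal L(\Pi,\Sigma)=\frac12+O(\epsilon^\kappa).$$
*The constants depend on $\Pi$ only through its components at $R'$.*

For fixed $\Pi$ the error is $O(h^\kappa)$. It remains a power of $h$ when $|\lambda_\pi|\le h^{-1+\delta}$ for a fixed $\delta>0$.

**Remark 1.2.** The conditions at $R'$ are our way of fixing the level, and they serve only to make the average unweighted. Theorem 6.1 is a weighted formula with arbitrary test vectors at the finite places of $R$.

**Theorem 1.3.** *Fix $C\ge1$ and a smooth vector $w\in\Pi_{R'}$. There exists $\kappa>0$ with the following property. Let $\Sigma$ be unramified outside $R$ and tempered at $R$, with $\mathcal O_{\pi,\sigma}\neq\varnothing$ and $\mathcal H_{\Sigma_{R'}}(w)\ge1/C$. Suppose that all eigenvalues of $\lambda_\sigma$ have modulus in $[T/C,CT]$, and that $\epsilon:=(1+|\lambda_\pi|)/T$ is sufficiently small. Then*
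$$\mathcal L(\Pi,\Sigma)\ll T^d\epsilon^\kappa .$$

**Remark 1.4.** The analytic conductor of $\Pi\times\Sigma^\vee$ is $\asymp T^{4d}$, so $T^d$ is the convexity bound. The conjecture of Ichino–Ikeda and Harris [II10, Har14] identifies $\mathcal L(\Pi,\Sigma)$ with a normalized central $L$-value. For everywhere tempered representations of unitary groups this is a theorem [BLZZ21, BCZ22]. Our results concern $\mathcal L$ itself and do not use the conjecture. We do not compute $\kappa$.

Both theorems rest on the following dynamical input. Let $S$ be a connected semisimple Lie group with finite center, and let $X=S/\Gamma$ be a compact quotient by a lattice. Let $\mathsf n\in\mathfrak s$ be nilpotent and regular in $\mathfrak s_{\mathbb C}$, and let $\mathfrak u$ be its centralizer, which is abelian. Call a probability measure $\nu$ on $X$ *$L$-tame* if
$$\exp(Y)_*\nu\le e^{\|Y\|/L}\nu\qquad\text{for all }Y\in\mathfrak u .$$
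For example, give $\mathfrak u$ the probability density proportional to $e^{-\|Y\|/L}$. Its image under any orbit map $Y\mapsto\exp(Y)x$ is $L$-tame.

**Theorem 1.5.** *There exist $\kappa>0$ and $\ell\in\mathbb N$ such that for all $L\ge1$, all $L$-tame $\nu$ and all $\phi\in C^\infty(X)$,*
$$\Bigl|\int\phi\,d\nu-\int\phi\,d\mu_X\Bigr|\ll L^{-\kappa}\|\phi\|_{C^\ell},$$
*where $\mu_X$ is the invariant probability measure.*

### 1.2. Historical background

The use of multiplicity one to average and bound periods goes back to work in rank one, notably that of Bernstein–Reznikov [BR10] and Venkatesh [Ven10]. Nelson–Venkatesh [NV21] carried this out in every rank. For fixed $\Pi$, they proved that the mean of $\mathcal L(\Pi,\Sigma)$ over families of fixed level tends to $1/2$, and deduced that $\mathcal L(\Pi,\Sigma)=o(T^d)$. They point out in [NV21, §1.1] that Ratner's theorem is the only ineffective step, and they predict that an effective substitute would give subconvexity.

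Nelson [Nel23] later proved subconvexity for unitary pairs by amplification, with an explicit exponent and with both representations varying. See [HN23, Mar23] for finite places and [Yan23] for general linear groups. We therefore claim novelty for Theorem 1.3 only in the orthogonal case. The key volume estimate in [Nel23] uses the one-dimensional center of $\mathrm U(W)$, which orthogonal groups lack. That method also averages over $\Pi$ rather than $\Sigma$. We know of no earlier rate for the Nelson–Venkatesh average in general rank, for either type of group.

Our starting point is the work of Sarkar [Sar25] on counting integral matrices with a given characteristic polynomial. He approximates a far conjugate of a torus, at a polynomial rate, by the centralizer of a regular nilpotent element. He then uses the fact that equidistribution of this centralizer requires no condition on the base point. He formulates that equidistribution as Hypothesis CE-Shah, and derives it in rank at most two from [KM96, LMW22, LMWY25]. Theorem 1.5 is a version of his hypothesis for compact quotients of quasi-split groups of any rank. Other non-horospherical unipotent groups are treated in [Lin25, LMY26].

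### 1.3. Outline of the proofs of Theorems 1.1 and 1.3

Following [NV21], we quantize a symbol $a$ on $\mathfrak g^*$ to an operator on $\Pi$. The integral of its diagonal kernel over $[\mathbf H]$ is a weighted sum of branching coefficients. The integral over $[\mathbf G]$ is its trace. The task is to show that the kernel is nearly constant.

The stabilizer of a point of $h\mathcal O_\pi$ is typically a torus. As $\epsilon\to0$, it degenerates to a regular nilpotent centralizer. Nelson and Venkatesh pass to the limit and obtain a measure invariant under this centralizer. We instead work at finite $h$, as in [Sar25], and average over a ball of radius $\epsilon^{-\eta}$ in the limiting Lie algebra. This gives
$$\left[\substack{\text{effective equidistribution}\\ \text{of regular centralizers}}\right]\leadsto\left[\substack{\text{pointwise Weyl law}\\ \text{inside }\Pi}\right]\leadsto\left[\substack{\text{effective averages}\\ \text{of }\mathcal L(\Pi,\Sigma)}\right].$$

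To prove Theorem 1.5, we show that a tame measure has almost full dimension, and then apply mixing as in [Ven10, LMW22]. We gain dimension by slicing boxes scale by scale, a technique taken from Bénard–He [BH24, BH25]. The argument is also related to the entropy argument of Margulis–Tomanov [MT94]; compare [LMY26].

We need no closing lemma and no projection theorem. The reason is Lemma 3.1: modulo $\mathfrak u$, two translates of the weight filtration are transverse one step earlier than they are in $\mathfrak s$. This produces a gain proportional to the missing dimension.

### 1.4. Organization

Section 2 states the local harmonic analysis that we quote. Section 3 contains two Lie theoretic lemmas. Section 4 proves Theorem 1.5 and uses only §2.4 and Lemma 3.1. Section 5 proves the pointwise Weyl law, and Section 6 proves Theorems 1.1 and 1.3.

## 2. Notation and preliminaries

### 2.1. Conventions

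All Lie groups are viewed as real groups, and $0<h\le1$. We write $\mathcal S$ for a $C^\ell$ norm of fixed large order. The order $\ell$ may increase, and the exponent $\kappa>0$ may decrease, finitely many times. The trace, Hilbert–Schmidt and operator norms are $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_{\rm op}$. A *symbol* is a smooth function on $\mathfrak g^*$ or $\mathfrak h^*$ supported in a fixed compact set.

### 2.2. Coadjoint orbits and quantization

This subsection applies equally to $H$, with $d_H=\frac12(\dim H-\dim\mathfrak c_H)$ in place of $d$. In each case of §1.1,
$$2d=\dim H+\dim\mathfrak c_H,\qquad d+d_H=\dim H .$$

A point of $\mathfrak g^*$ is *regular* if its orbit has dimension $2d$. On the regular set, $\xi\mapsto[\xi]$ is a submersion, and orbits are open in its fibers [Kos63]. We write $d\omega$ for the normalized symplectic measure on orbits. Suppose that $\pi$ is tempered, and is generic or has regular infinitesimal character. Then $\mathcal O_\pi$ is a finite union of regular orbits, and in the second case it is a single orbit [Ros82, NV21].

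Fix an even cutoff $\chi\in C_c^\infty(\mathfrak g)$ with sufficiently small support, equal to $1$ near $0$. For a unitary representation $\pi$, put
$$\pi_h(f)=\int_{\mathfrak g}f(Y)\pi(\exp hY)\,dY,\qquad\mathrm{Op}(a)=\pi_h(\chi(h\,\cdot)\check a),\qquad\check a(Y)=\int a(\xi)e^{-i\xi(Y)}d\xi .$$
Here $dY$ agrees with Haar measure at the identity, and $d\xi$ is the dual measure. We have $\mathrm{Op}(a)^*=\mathrm{Op}(\bar a)$.

The notation $\mathsf O(M)$ stands for an operator $\pi_h(f)$, where $f$ is supported on the set where $hY$ is small, and a Schwartz norm of $f$ of fixed large order is $O(M)$. We quote the following facts from the operator calculus of [NV21]. They express the Baker–Campbell–Hausdorff formula to first order. For symbols $a,a'$ and for $g$ near the identity,
$$\mathrm{Op}(a)=\mathsf O(\mathcal S(a)),\qquad\mathsf O(M)\mathsf O(M')=\mathsf O(MM'),\tag{2.1}$$
$$\mathrm{Op}(a')\mathrm{Op}(a)=\mathrm{Op}(a'a)+\mathsf O(h\mathcal S(a')\mathcal S(a)),\tag{2.2}$$
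$$\pi(g)\mathrm{Op}(a)\pi(g)^{-1}=\mathrm{Op}(ga)+\mathsf O(h\mathcal S(a)).\tag{2.3}$$
Formula (2.2) also holds when $a'$ is a symbol on $\mathfrak h^*$, quantized through $\pi|_H$. If $\pi$ is irreducible with infinitesimal character $\lambda_\pi\in\mathfrak c_G\otimes\mathbb C$, and $p$ is a fixed invariant polynomial, then
$$\|\mathrm{Op}(pa)-p(h\lambda_\pi)\mathrm{Op}(a)\|_{\rm op}\ll h\mathcal S(a).\tag{2.4}$$

We also quote three consequences of the Kirillov formula [NV21, §12]. They are uniform over tempered $\pi$ with $\mathcal O_\pi$ regular:
$$\|\mathsf O(M)\|_1\ll h^{-d}M,\tag{2.5}$$
$$h^d\operatorname{tr}\mathrm{Op}(a)=\int_{h\mathcal O_\pi}a\,d\omega+O(h\mathcal S(a)),\tag{2.6}$$
$$\|\mathrm{Op}(a)\|_2\ll_{a,N}h^N\quad\text{if }\operatorname{supp}a\cap h\mathcal O_\pi=\varnothing.\tag{2.7}$$
The last one comes from the full asymptotic expansions in (2.2) and (2.6), whose terms are differential operators applied to the symbols.

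### 2.3. Stable elements and relative characters

A pair $(\lambda,\mu)\in\mathfrak c_G\times\mathfrak c_H$ is *stable* if $\lambda$ and $\mu$ have no common eigenvalue. An element $\xi\in\mathfrak g^*$ is *stable* if $([\xi],[\xi_H])$ is. We use three results of Nelson–Venkatesh.

**(A)** [NV21, §14]. Stable elements are regular. The map $\xi\mapsto([\xi],[\xi_H])$ from stable elements to stable pairs is a principal $\mathbf H$-bundle of varieties.

The Galois cohomology class of a real fiber is locally constant. Hence, over a contractible open set of stable pairs, the set of real points is either empty or a trivial $H$-bundle. We give each nonempty fiber the Haar measure of $H$.

**(B)** [NV21, §17]. There is a Lebesgue measure $d\mu$ on $\mathfrak c_H$ such that
$$\int_{\mathfrak h^*}b=\int_{\mathfrak c_H}\int_{[\eta]=\mu}b\,d\omega\,d\mu,\qquad\int_{\mathcal O}a\,d\omega=\int_{\mathfrak c_H}\int_{\xi\in\mathcal O,\ [\xi_H]=\mu}a\;d\mu .$$
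Here $\mathcal O\subset\mathfrak g^*$ is a regular orbit and $a$ is supported on stable elements. We write $|\Omega|=\int_\Omega d\mu$.

**(C)** [NV21, §§18–19]. The form $\mathcal H_\sigma$ is nonnegative, and it extends linearly from the operators $\phi\otimes\bar\phi$ to smoothing operators on $\pi$. Let $a$ be real and supported in a fixed compact set of stable elements, with derivatives of order $j$ bounded by $O_j(h^{-j/4})$. Then, uniformly in tempered $\pi$ and $\sigma$,
$$\mathcal H_\sigma(\mathrm{Op}(a)^2)=\int_{h\mathcal O_{\pi,\sigma}}a^2+O(h^{1/2}).$$

### 2.4. Regular nilpotent elements

Let $S$, $\mathsf n$ and $\mathfrak u$ be as in Theorem 1.5, and put $n=\dim S$. Complete $\mathsf n$ to an $\mathfrak{sl}_2$-triple whose semisimple element $\mathsf h$ satisfies $[\mathsf h,\mathsf n]=\mathsf n$. Put
$$u_s=\exp(s\mathsf n),\qquad g_t=\exp(t\mathsf h).$$
By [Kos59], each irreducible constituent of $\mathfrak s$ has weights $-j,\dots,j$ for an integer $j\ge1$, and $\mathfrak u$ is the sum of the highest weight lines. Let $\mathfrak s=\bigoplus_{k=-m}^m\mathfrak s_k$ be the weight decomposition. Choose an inner product for which it is orthogonal and $\|\mathsf n\|=1$. Since $\mathfrak u$ raises weights,
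$$\|\mathrm{Ad}\exp Y\|\ll(1+\|Y\|)^{2m}\qquad(Y\in\mathfrak u).\tag{2.8}$$
We write $B(r)$ for the closed ball of radius $r$ in $\mathfrak s$, and $|P|$ for the volume of $P\subset\mathfrak s$. For $k\in\mathbb Z$, put
$$W_k^s=\mathrm{Ad}(u_{-s})\bigoplus_{i\le k}\mathfrak s_i .$$

## 3. Lie theoretic estimates near a regular nilpotent element

The first lemma is the source of the gain in Section 4.

**Lemma 3.1.** *There exists $C>0$ such that for all $k\in\mathbb Z$ and all distinct $s,s'\in[0,1]$,*
$$\bigl|(B(1)\cap W_k^s)+(B(1)\cap W_{-k-2}^{s'})+(B(1)\cap\mathfrak u)\bigr|\gg|s-s'|^C .$$

*Proof.* We first show that the three subspaces span $\mathfrak s$. It suffices to work in one irreducible constituent, with a lowest weight vector $v$ of weight $-j$. Let $l$ be a linear form vanishing on all three subspaces, and put
$$p(z)=l(\mathrm{Ad}(u_{-z})v),\qquad\text{so that}\qquad p^{(i)}(z)=\pm\,l(\mathrm{Ad}(u_{-z})\,\mathrm{ad}(\mathsf n)^iv).$$
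Since $l$ kills the highest weight line, $\deg p\le2j-1$. On the other hand, $p$ vanishes to order at least $j+k+1$ at $s$, and to order at least $j-k-1$ at $s'$. These numbers add up to $2j$, and if one is negative then the other exceeds $2j$. Hence $p=0$, and so $l=0$.

Now apply $\mathrm{Ad}(u_{s'})$, which is bounded with bounded inverse and fixes $\mathfrak u$. The addition map from the three subspaces to $\mathfrak s$ becomes a matrix with entries polynomial in $s-s'$. The square of the volume in question is comparable to the sum of the squares of its maximal minors. This sum is a polynomial in $s-s'$ with no nonzero real root. Finally, only finitely many $k$ give distinct subspaces. ∎

The second lemma lets us use the limiting centralizer on nearby orbits. Take $S=[G,G]^\circ$, and identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form. Let $\xi_0\in\mathfrak g^*$ correspond to a regular nilpotent $\mathsf n$.

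**Lemma 3.2.** *There is a neighborhood $\mathcal V$ of $\xi_0$ with the following property. Let $\mathcal O$ be a union of regular orbits with a common invariant $\lambda$, where $|\lambda|\le\epsilon\le1$. Suppose that $\mathcal O$ meets $\mathcal V$. Then there is a point $\xi\in\mathcal O$ with $\|\xi-\xi_0\|\ll\epsilon$ for which the following hold.*

1. *For all $Y\in\mathfrak u$, we have $\|\exp(Y)\xi-\xi\|\ll(1+\|Y\|)^{2m}\epsilon$.*
2. *For each $a\in C_c^\infty(\mathcal V)$ there is $\tilde a\in C_c^\infty(S)$, supported near the identity, with $\|\tilde a\|_{C^1}\ll\mathcal S(a)$ and with the following property. If $c\ge0$ is a symbol supported within a small distance $r$ of $\xi$, and $\int_{\mathcal O}c\,d\omega=1$, then*
$$\sup_{\mathcal O}\Bigl|a-\int_S\tilde a(g)\,gc\,dg\Bigr|\ll r\,\mathcal S(a).$$

*Proof.* Choose a smooth local section $\lambda\mapsto\xi_\lambda$ of $\mathfrak g^*\to\mathfrak c_G$ through $\xi_0$, and a complement $\mathfrak r$ to $\mathfrak u$ in $\mathfrak s$. Then $(Z,\lambda)\mapsto\exp(Z)\xi_\lambda$ is a chart on a product of small balls in $\mathfrak r\times\mathfrak c_G$. Let $\mathcal V$ be the image of a smaller product. If $\mathcal O$ meets $\mathcal V$, its intersection with the chart is the whole slice through $\xi:=\xi_\lambda$. Clearly $\|\xi-\xi_0\|\ll\epsilon$. Since $\exp(Y)$ fixes $\xi_0$, part (1) follows from (2.8).

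For part (2), fix a bump function $\psi\ge0$ on $S$ which is positive at the identity. The submersion $g\mapsto g\xi_\lambda$ pushes $\psi\,dg$ forward to $\psi_\lambda\,d\omega$, where $\psi_\lambda$ is smooth in all variables. After shrinking $\mathcal V$, we have $\psi_\lambda\gg1$ there. Put
$$\tilde a(g)=\psi(g)\,(a/\psi_\lambda)(g\xi).$$
Then $g\mapsto g\xi$ pushes $\tilde a\,dg$ forward to $a\,d\omega$.

The measure $(\int\tilde a(g)\,gc\,dg)\,d\omega$ is the average, against $c(\xi')\,d\omega(\xi')$, of the pushforwards of $\tilde a\,dg$ under $g\mapsto g\xi'$. Write $\xi'=\exp(Z)\xi$ with $\|Z\|\ll r$. That pushforward equals the pushforward of $\tilde a(g\exp(-Z))\,dg$ under $g\mapsto g\xi$. The difference $\tilde a(g\exp(-Z))-\tilde a(g)$ is $O(r\mathcal S(a))$ and has support in a fixed compact set. Its pushforward therefore has density $O(r\mathcal S(a))$. ∎

## 4. Effective equidistribution of regular centralizers

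In this section we prove Theorem 1.5. For $P\subset\mathfrak s$ and $x\in X$, we abbreviate $\exp(P)x$ to $Px$.

### 4.1. Reduction to a dimension estimate

**Proposition 4.1.** *For every $\delta>0$ there exist $\alpha,\gamma\in(0,1]$ with the following property. If $L$ is large, $\nu$ is $L$-tame and $r=L^{-\gamma}$, then*
$$\nu\{x:\nu(B(r)x)>r^{n-\delta}\}\ll r^\alpha .$$

*Proof that Proposition 4.1 implies Theorem 1.5.* We may assume that $L$ is large, $\int\phi\,d\mu_X=0$ and $\mathcal S(\phi)=1$. The element $\mathsf h$ projects nontrivially to every simple factor of $\mathfrak s$, so $g_t$ is exponentially mixing [KM96, §2.4]. The Cartan decomposition of $u_s$ in the principal $\mathrm{SL}_2$ then gives
$$|\langle u_s\phi,\phi\rangle|\ll(1+|s|)^{-\kappa_0}$$
for some $\kappa_0\in(0,1)$. Apply the proposition with $\delta=\kappa_0/(16m)$, and put
$$s_0=r^{-1/(4m)}\le L^{1/4},\qquad\psi(x)=\frac1{s_0}\int_0^{s_0}\phi(u_sx)\,ds .$$
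Tameness gives $\int\phi\,d\nu=\int\psi\,d\nu+O(s_0/L)$. By (2.8), $\psi$ has Lipschitz constant $O(r^{-1/2})$. By mixing, $\|\psi\|_{L^2}\ll s_0^{-\kappa_0/2}=r^{2\delta}$.

Let $\nu'$ be the restriction of $\nu$ to the complement of the exceptional set in the proposition. For a small constant $c$, every ball of radius $cr$ has $\nu'$-measure at most $r^{n-\delta}$. Replacing $|\psi|$ by its averages over such balls gives
$$\int|\psi|\,d\nu\ll r^\alpha+r^{1/2}+r^{-\delta}\|\psi\|_{L^1}\ll r^\alpha+r^\delta .\qquad∎$$

### 4.2. Densities of convex bodies

Fix an integer $J\ge10m$. Let $t$ be large in terms of $J$, and let $\nu$ be a probability measure on $X$. For functions $\varphi,\varphi'$ of $(x,s,s')\in X\times[0,1]^2$, we write $\varphi\preceq\varphi'$ if
$$(\nu\times ds\,ds')\{\varphi>\varphi'+y\}\le Ce^{-\alpha y}\qquad\text{for all }y\ge0 .$$
Here $C,\alpha>0$ may depend on $J$, but not on $t$ or $\nu$.

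This relation is transitive, and it is compatible with sums and with multiplication by positive constants. We use these rules a number of times bounded in terms of $J$. Bounded functions are $\preceq0$, and so is $\log(1/|s-s'|)$. In contrast, *constants implied in the notation $O(t)$ never depend on $J$*.

A *body* is a compact symmetric convex subset of $\mathfrak s$ with nonempty interior. Its logarithmic density is
$$D_P(x)=\log\frac{\nu(Px)}{|P|}.$$
Call a collection of bodies *flat* if, for some $\rho\le e^{-t}$, they all lie between $B(\rho^{3/2})$ and $B(\rho)$ up to bounded dilation. For $Y,Y'=O(\rho)$ we have
$$\exp(Y)\exp(Y')=\exp(Y+Y'+Z),\qquad\|Z\|\ll\rho^2 .$$
Thus $Z\in\frac1{10}P$ for every member $P$ of the collection. The maps $Y\mapsto\exp(Y)x$ are injective at this scale. Note also that $y\in Px$ if and only if $x\in Py$.

We will repeatedly use the following observation. If $A\subset Px$ for every $x\in A$, then
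$$\int_A\frac{d\nu(x)}{\nu(Px)}\le1.\tag{4.1}$$

**Lemma 4.2.** *Let $\{P,Q\}$ be flat, with $\rho$ as above.*

1. *If $P\subset Q$, then $D_Q\preceq D_P\le D_Q+\log(|Q|/|P|)$.*
2. *We have $D_P+D_Q\preceq D_{P\cap Q}+D_{P+Q}$.*
3. *If $\nu$ is $1$-tame and $V=B(\rho)\cap\mathfrak u$, then $D_P\preceq D_{P+V}$.*

By part (1), bodies that agree up to bounded dilation are interchangeable in any inequality $\preceq$.

*Proof.* (1) The second inequality is trivial. For the first, cover $Q$ by $O(|Q|/|P|)$ translates $Y_i+P/4$ with $Y_i\in Q$. For any $y$, each set $(Y_i+P/4)y$ satisfies the hypothesis of (4.1). Hence
$$\int\frac{\nu(Qx)}{\nu(Px)}\,d\nu(x)=\int\int_{Qy}\frac{d\nu(x)}{\nu(Px)}\,d\nu(y)\ll\frac{|Q|}{|P|}.$$
Now apply Markov's inequality.

(2) Put $M=3(P\cap Q)$ and $K=2(P+Q)$. Then
$$\int\frac{\nu(Px)\nu(Qx)}{\nu(Mx)\,\nu(2Kx)}\,d\nu(x)=\iint\int_{Py\cap Qz}\frac{d\nu(x)}{\nu(Mx)\,\nu(2Kx)}\,d\nu(y)\,d\nu(z).$$
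If $x\in Py\cap Qz$, then
$$Py\cap Qz\subset Mx,\qquad z\in Ky,\qquad Ky\subset2Kx .$$
By (4.1), the inner integral is at most $\mathbf 1_{Ky}(z)/\nu(Ky)$. The whole integral is therefore at most $1$.

We also have $|P\cap Q|\,|P+Q|\asymp|P|\,|Q|$. To see this, replace $P$ and $Q$ by their John ellipsoids and diagonalize these simultaneously. Markov's inequality now gives $D_P+D_Q\preceq D_M+D_{2K}$, and part (1) finishes the proof.

(3) Choose a maximal set $Y_1,\dots,Y_N\in V$ such that the sets $Y_i+2P$ are disjoint. The sets $Y_i+5P$ cover $P+V$, so $|P+V|\ll N|P|$. The sets $\exp(Y_i)Px$ are disjoint and lie in $2(P+V)x$. By tameness, each has measure at least $e^{-1}\nu(Px)$. Hence $D_P\le D_{2(P+V)}+O(1)$. ∎

Put $B_j=B(e^{-jt})$ and $D_j=D_{B_j}$ for $4m\le j\le J+m$. Then
$$0\preceq D_j\le njt+O(1),\qquad0\preceq D_{j+1}-D_j\le nt.\tag{4.2}$$
For the first inequality, cover $X$ by $O(1/|B_j|)$ small balls and use (4.1) to get $\int e^{-D_j}d\nu\ll1$. The others follow from $\nu(X)=1$ and Lemma 4.2(1).

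### 4.3. The contraction inequality

Put
$$j_0=5m,\qquad N=J-j_0+1,\qquad E_\nu=\sum_{j=j_0}^JD_j .$$

**Lemma 4.3.** *There is a constant $C_0$, independent of $J$, with the following property. Suppose that $\nu$ is $1$-tame and that $E_\nu\preceq Mt$ for a constant $M\ge0$. Let $\nu'=(g_t)_*\nu$. Then, with respect to $\nu'$,*
$$E_{\nu'}\preceq M't,\qquad M'=\Bigl(1-\frac1{2N}\Bigr)M+\frac{C_0}2 .$$

*Proof.* Put $Q_j^s=\mathrm{Ad}(g_tu_s)^{-1}B_j$. For a subspace $W\subset\mathfrak s$, put
$$B_j[W]=B_{j+1}+(B_j\cap W),\qquad\Delta_j(W)=D_{j+1}-D_{B_j[W]} .$$
Then $\Delta_j(0)=0$, and Lemma 4.2(1) gives
$$0\preceq\Delta_j(W)\preceq nt.\tag{4.3}$$

*Claim 1. For all $k$, we have $D_{j+1}-D_j\preceq\Delta_j(W_k^s)+\Delta_j(W_{-k-2}^{s'})$.*

*Proof of Claim 1.* Let $P=B_j[W_k^s]$, $Q=B_j[W_{-k-2}^{s'}]$ and $V=B_j\cap\mathfrak u$. Since $P\cap Q\supset B_{j+1}$, the three parts of Lemma 4.2 give
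$$D_P+D_Q\preceq D_{j+1}+D_{P+Q+V}.$$
The body $P+Q+V$ lies in $5B_j$. By Lemma 3.1, its volume is $\gg|s-s'|^C|B_j|$. Thus $D_{P+Q+V}\preceq D_j$, which proves the claim.

*Claim 2. For $j_0\le j\le J$, we have $D_{Q_j^s}\preceq D_{j+m}-\sum_{k=-m}^{m-1}\Delta_{j+k}(W_k^s)$.*

*Proof of Claim 2.* For $|k|\le m$, define
$$P_k=\mathrm{Ad}(u_{-s})\sum_{i=-m}^m\bigl(B_{j+\max(i,k)}\cap\mathfrak s_i\bigr).$$
These bodies form a flat collection because $j\ge5m$. Write $\approx$ for equality up to bounded dilation. Since $\mathrm{Ad}(u_{\pm s})$ is bounded,
$$P_{-m}\approx Q_j^s,\qquad P_m\approx B_{j+m},$$
and for $k<m$,
$$P_k\cap B_{j+k+1}\approx P_{k+1},\qquad P_k+B_{j+k+1}\approx B_{j+k}[W_k^s].$$
Lemma 4.2(2) gives $D_{P_k}\preceq D_{P_{k+1}}-\Delta_{j+k}(W_k^s)$. Summing over $k$ proves the claim.

Put $E^s=\sum_{j=j_0}^JD_{Q_j^s}$. Shifting the range of $j$ by at most $m$ affects at most $2m$ terms. Hence Claim 2, (4.2) and (4.3) give
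$$E^s\preceq E_\nu+mD_J-\sum_{k=-m-1}^{m-1}\ \sum_{j=j_0}^{J-1}\Delta_j(W_k^s)+O(t).$$
We have included the term $k=-m-1$, which is zero.

The range of $k$ now has $2m+1$ elements and is preserved by $k\mapsto-k-2$. Add the same inequality for $s'$ and apply Claim 1. The sum over $j$ telescopes, and we obtain
$$E^s+E^{s'}\preceq2E_\nu+2mD_J-(2m+1)(D_J-D_{j_0})+O(t)\preceq2E_\nu-D_J+C_0t .$$
By (4.2) we have $E_\nu\preceq ND_J$. Therefore
$$E^s+E^{s'}\preceq(2-1/N)E_\nu+C_0t\preceq2M't .$$

Let $p_y(x)$ be the measure of $\{s:E^s(x)>M't+y\}$. The last inequality gives $\int p_y^2\,d\nu\le Ce^{-2\alpha y}$. By Cauchy–Schwarz, $E^s\preceq M't$.

Finally, $|Q_j^s|=|B_j|$, and tameness gives
$$\nu'(B_j\,g_tu_sx)=\nu(u_sQ_j^sx)\le e\,\nu(Q_j^sx).$$
Thus $E_{\nu'}(g_tu_sx)\le E^s(x)+N$. Since $\nu'\le e\,(g_tu_s)_*\nu$ for every $s\in[0,1]$, the lemma follows. ∎

*Proof of Proposition 4.1.* Choose an even $J\ge10m$ with $\delta J/2>2C_0+3$. Then choose an integer $I\ge J$ with $(1-\frac1{2N})^InJ\le1$. Define $t$ by $e^{mIt}=L$. Since $\|\mathrm{Ad}(g_{it})\|\le L$ for $0\le i\le I$, the measures $(g_{-it})_*\nu$ are all $1$-tame.

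By (4.2), the measure $(g_{-It})_*\nu$ satisfies the hypothesis of Lemma 4.3 with $M=nJN$. Applying the lemma $I$ times gives
$$E_\nu\preceq(C_0+1)Nt .$$
Again by (4.2), $\frac J2D_{J/2}\preceq E_\nu$. Hence $D_{J/2}\preceq(2C_0+2)t$. Outside a set of measure $O(e^{-\alpha t})$ we therefore have
$$\nu(B_{J/2}\,x)\le|B_{J/2}|\,e^{(2C_0+3)t}.$$
This is the proposition with $r=e^{-Jt/2}$ and $\gamma=J/(2mI)$, after adjusting $\alpha$. ∎

## 5. Effective equidistribution inside an automorphic representation

We return to the setting of §1.1, and put $S=[G,G]^\circ$ and $\epsilon=h(1+|\lambda_\pi|)$.

Fix a positive operator $\tau$ on $\Pi_{R'}$ of finite rank and trace one. We require that its range consist of smooth vectors, and that it commute with the compact archimedean groups. Tensor it with the spherical projectors outside $R$. It then commutes with a compact open subgroup $K'$ of $\mathbf G(\mathbb A^{\mathfrak q})$.

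Let $\mathbf Z$ be the center of $\mathbf G$, and put
$$X=\mathbf Z(\mathbb A)\mathbf G(F)\backslash\mathbf G(\mathbb A)/K'.$$
We let $S$ act by $g\cdot x=xg^{-1}$. Then $X$ is a finite union of compact quotients of $S$ by lattices. For a function $\Phi$ on $X$, let $\Phi^S$ be its average along $S$-orbits.

For a trace class operator $A$ on $\pi$, let $[A]\in L^1(X)$ be the diagonal kernel of $A\otimes\tau$. That is, if $A\otimes\tau=\sum c_i\,\phi_i\otimes\bar\phi_i'$, then $[A]=\sum c_i\phi_i\bar\phi_i'$. With the measure coming from $[\mathbf G]$,
$$\int_X[A]=\operatorname{tr}A,\qquad\|[A]\|_{L^1}\le\|A\|_1,\qquad[\pi(g)A\pi(g)^{-1}](x)=[A](g^{-1}\cdot x).$$
Conjugating $\pi_h(f)$ by $g$ replaces $f$ by $f\circ\mathrm{Ad}(g^{-1})$. Hence (2.5) bounds the $L^1$ norms of the derivatives of $[\pi_h(f)]$. Sobolev embedding gives
$$\|[\mathsf O(M)]\|_{C^1}\ll h^{-d}M.\tag{5.1}$$

The main result of this section is the following pointwise Weyl law.

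**Theorem 5.1.** *There exists $\kappa>0$ such that, for $\epsilon\le1$ and all symbols $a$ supported in a fixed compact set of regular elements,*
$$\bigl\|[\mathrm{Op}(a)]-[\mathrm{Op}(a)]^S\bigr\|_\infty\ll h^{-d}\epsilon^\kappa\mathcal S(a).$$

*Proof.* By (5.1), we may assume that $\epsilon$ is small. It suffices to show that
$$h^d\int_X\Psi\,[\mathrm{Op}(a)]\ll\epsilon^\kappa\mathcal S(a)\mathcal S(\Psi)\qquad\text{whenever }\Psi^S=0.\tag{5.2}$$
Indeed, apply (5.2) to $\Psi-\Psi^S$, where $\Psi$ is a bump function of mass one and radius $r$. Together with (5.1), this bounds the left side of the theorem by $h^{-d}\mathcal S(a)(r+\epsilon^\kappa r^{-n-\ell})$. We then take $r$ to be a small power of $\epsilon$.

*Claim. Every symbol $c$ satisfies $h^d\|\mathrm{Op}(c)\|_1\ll\sup_{h\mathcal O_\pi}|c|+h^{1/2}\mathcal S(c)$.*

*Proof of the Claim.* Fix a symbol $c_1$ equal to $1$ on the support of $c$. By (2.2) and (2.5),
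$$\|\mathrm{Op}(c)\|_1\le\|\mathrm{Op}(c_1)\|_2\|\mathrm{Op}(c)\|_2+O(h^{1-d}\mathcal S(c)).$$
By (2.2), (2.5) and (2.6),
$$h^d\|\mathrm{Op}(c)\|_2^2=\int_{h\mathcal O_\pi}|c|^2d\omega+O(h\mathcal S(c)^2),$$
and likewise $h^d\|\mathrm{Op}(c_1)\|_2^2\ll1$. The claim follows.

We now prove (5.2), assuming that $\mathcal S(a)=\mathcal S(\Psi)=1$. If the support of $a$ misses $h\mathcal O_\pi$, then the Claim suffices, because $h\le\epsilon$. For small $\epsilon$, this covers symbols supported near a non-nilpotent point. By a partition of unity, we may therefore assume that $a\in C_c^\infty(\mathcal V)$, where $\mathcal V$ is one of finitely many neighborhoods from Lemma 3.2 and meets $\mathcal O=h\mathcal O_\pi$. Let $\xi$, $\tilde a$ and $\mathfrak u$ be as in that lemma.

Put $L=\epsilon^{-\eta}$ and $\rho=L^{-4m-1}$. Here $\eta>0$ is a small constant, and in particular $\rho\ge\epsilon$. Let $b=b_0^2$, where $b_0$ is a real bump function of radius $\rho$ at $\xi$, normalized so that $\int_{\mathcal O}b\,d\omega=1$. Then $\mathcal S(b_0)\ll L^{O(1)}$. For small $\eta$, (2.2), (2.5) and (2.6) give
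$$\|\mathrm{Op}(b)\|_1\ll h^{-d}.\tag{5.3}$$

Let $Y\in\mathfrak u$ with $\|Y\|\le L^2$. By (2.8) and Lemma 3.2(1), the symbol $\exp(Y)b$ is supported within $O(1/L)$ of $\xi$. It has mass one on $\mathcal O$, and its $C^\ell$ norm is $\ll L^{O(1)}$. Lemma 3.2(2) and the Claim give
$$h^d\Bigl\|\mathrm{Op}(a)-\int_S\tilde a(g)\,\mathrm{Op}(g\exp(Y)b)\,dg\Bigr\|_1\ll L^{-1}+h^{1/2}L^{O(1)}.$$

Next write $\exp(Y)$ as a product of $O(L^2)$ equal factors near the identity. Apply (2.3) and (2.5) to each factor, and then to $g$. This shows that $\mathrm{Op}(g\exp(Y)b)$ differs from the conjugate of $\mathrm{Op}(b)$ by $g\exp(Y)$ by $O(h^{1-d}L^{O(1)})$ in trace norm. For small $\eta$ we conclude that
$$h^d\int_X\Psi\,[\mathrm{Op}(a)]=h^d\int_S\tilde a(g)\int_X\Psi(g\exp(Y)\cdot x)\,[\mathrm{Op}(b)](x)\,dx\,dg+O(L^{-1}).$$

The left side does not depend on $Y$. Average over $Y\in\mathfrak u$ with density proportional to $e^{-\|Y\|/L}$. The range $\|Y\|>L^2$ has probability $O(1/L)$, and both integrals are bounded, so this range is harmless. By Theorem 1.5, the average of $\Psi(g\exp(Y)\cdot x)$ is $O(L^{-\kappa})$, uniformly in $x$ and in $g\in\operatorname{supp}\tilde a$. Now (5.3) gives (5.2). ∎

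**Corollary 5.2.** *For real $a$ as in Theorem 5.1,*
$$h^d\int_{[\mathbf H]}[\mathrm{Op}(a)^2]=\int_{h\mathcal O_\pi}a^2\,d\omega+O(\epsilon^\kappa\mathcal S(a)^2).$$

*Proof.* By (2.2), (2.6), (5.1) and Theorem 5.1, it suffices to show that an $S$-invariant function $\Phi$ on $X$ has the same integral over $[\mathbf H]$ as over $[\mathbf G]$.

Let $\mathbf G^{\rm sc}$ be $\mathrm{Spin}(V)$ or $\mathrm{SU}(V)$. The group $S$ is normal in $\mathbf G(\mathbb A)$ and has no compact factor. By strong approximation, $\Phi$ is invariant under the image of $\mathbf G^{\rm sc}(\mathbb A)$. It is therefore a finite linear combination of characters of $\mathbf G(\mathbb A)$ that are trivial on $\mathbf G(F)$ and on that image.

For finite $v$, the group $\mathbf G(F_v)$ is generated by $\mathbf H(F_v)$ and the image of $\mathbf G^{\rm sc}(F_v)$. In the unitary case this follows by taking determinants. In the orthogonal case it follows from the surjectivity of the spinor norm in dimension at least three. So if one of our characters is trivial on $\mathbf H(\mathbb A)$, then it is trivial at all finite places, and hence trivial by real approximation.

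Thus each nontrivial character has integral zero over both quotients. The two quotients have the same volume, which finishes the proof. ∎

## 6. Effective averages of branching coefficients

For an operator $B=\mathsf O(M)$, let $\mathsf R(B):\Pi\to L^2([\mathbf H])$ be $B\otimes\tau^{1/2}$ followed by restriction. Then
$$\|\mathsf R(B)\|_2^2=\int_{[\mathbf H]}[BB^*]\ll h^{-d}M^2\tag{6.1}$$
by (2.1) and (5.1).

Suppose that $\sigma=\Sigma_{\mathfrak q}$ is tempered and $\mathcal H_\sigma\ne0$. Multiplicity one at $\mathfrak q$ [SZ12] gives a number $\mathcal L_\tau(\Sigma)\ge0$ such that
$$\|\mathrm{pr}_\Sigma\mathsf R(B)\|_2^2=\mathcal L_\tau(\Sigma)\,\mathcal H_\sigma(BB^*).\tag{6.2}$$
Whenever $\mathcal L(\Pi,\Sigma)$ is defined, we have $\mathcal L_\tau(\Sigma)=\mathcal L(\Pi,\Sigma)\,\mathcal H_{\Sigma_{R'}}(\tau)$.

For $\Omega'\subset\mathfrak c_H$, put
$$\mathcal G(\Omega')=\{\Sigma:\sigma\text{ is tempered},\ h\lambda_\sigma\in\Omega',\ \mathcal O_{\pi,\sigma}\ne\varnothing\}.$$
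The general form of our asymptotic formula is the following.

**Theorem 6.1.** *Suppose that $\epsilon$ is sufficiently small and that (1.1) holds. Then $\mathcal H_\sigma\neq0$ for all $\Sigma\in\mathcal G(\Omega)$, and*
$$\sum_{\Sigma\in\mathcal G(\Omega)}\mathcal L_\tau(\Sigma)=h^{-d}\bigl(|\Omega|+O(\epsilon^\kappa)\bigr).$$

We first need a lemma to discard the other representations, including the non-tempered ones.

**Lemma 6.2.** *Fix $b\in C_c^\infty(\mathfrak h^*)$ supported on regular semisimple elements, and let $\sigma$ be an irreducible unitary representation of $H$. Then $\|\mathrm{Op}(b)\|_{\rm op}\ll h$ on $\sigma$, unless $\sigma$ is tempered and $h\mathcal O_\sigma$ meets $\operatorname{supp}b$.*

*Proof.* We may assume that $h$ is small. Let $\mathcal C\subset\mathfrak c_H\otimes\mathbb C$ be a compact neighborhood of $[\operatorname{supp}b]$ on which the discriminant does not vanish. Let $p_i$ be the coordinates on $\mathfrak c_H$, and put $\mu_i=p_i(h\lambda_\sigma)$.

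Suppose first that $h\lambda_\sigma\notin\mathcal C$. Write
$$b=\sum_i(p_i-\mu_i)b_i,\qquad b_i=\frac{b\,\overline{(p_i-\mu_i)}}{\sum_l|p_l-\mu_l|^2}.$$
Then $\mathcal S(b_i)\ll1$, and (2.4) gives the bound.

Suppose now that $h\lambda_\sigma\in\mathcal C$. Then $\lambda_\sigma$, viewed in a Cartan subalgebra, lies at distance $\gg1/h$ from every root hyperplane. We claim that $\sigma$ is tempered. The lemma then follows from (2.7).

If $\sigma$ is not tempered, it is the Langlands quotient attached to a tempered representation $\sigma_0$ of a proper Levi factor and a parameter $\nu$ with $\operatorname{Re}\nu\ne0$. By unitarity, $\operatorname{Re}\nu$ is bounded, and some Weyl element fixes $\sigma_0$ and sends $\nu$ to $-\bar\nu$ [Kna86, Chapters VIII and XVI]. Hence a nontrivial element of the complex Weyl group fixes $\lambda_{\sigma_0}+i\operatorname{Im}\nu$. This point lies on a root hyperplane and is within $O(1)$ of $\lambda_\sigma$, a contradiction. ∎

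*Proof of Theorem 6.1.* Choose open convex sets $\Omega\subset\Omega_1\Subset\Omega_2$ such that $\overline{\Omega_2}$ satisfies the same hypotheses as $\Omega$. Choose a ball $\Lambda\subset\mathfrak c_G$ about $0$ such that $\Lambda\times\Omega_2$ consists of stable pairs. By (1.1) and (A), the bundle of stable elements over this set has a smooth section $\xi(\lambda,\mu)$. We fix it independently of $\Pi$ and $h$.

Regular orbits are open in their fibers, so connectedness gives two facts. First, $\xi(h\lambda_\pi,\mu)\in h\mathcal O_\pi$ for every $\mu\in\Omega_2$. Second, the orbit $\mathcal O_\mu=H\cdot\xi(\lambda,\mu)_H$ does not depend on $\lambda$. It follows that
$$\Sigma\in\mathcal G(\Omega_1)\iff\sigma\text{ is tempered and }h\mathcal O_\sigma\text{ meets }\mathcal W:=\bigcup_{\mu\in\Omega_1}\mathcal O_\mu.\tag{6.3}$$
In this case $h\mathcal O_\sigma=\mathcal O_{h\lambda_\sigma}$. The set $\mathcal W$ is open, since it is the image of an open subset of $\mathfrak g^*$.

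Let $k:\Omega_2\to[0,1]$ be smooth, with support in a fixed compact set. Suppose that its derivatives of order $j$ are $O_j(\epsilon^{-\eta j})$, where $\eta\le1/4$ is a small constant. Define a symbol by
$$a(s\cdot\xi(\lambda,\mu))=a_1(s)a_2(\lambda)k(\mu).$$
Here $a_1\in C_c^\infty(H)$ and $a_2\in C_c^\infty(\Lambda)$ are fixed and real, with $\int a_1^2=1$ and with $a_2=1$ near $0$. Put
$$P_k(\Sigma)=\|\mathrm{pr}_\Sigma\mathsf R(\mathrm{Op}(a))\|_2^2\ge0 .$$
We establish three properties of these numbers.

By Parseval, Corollary 5.2 and (B),
$$h^d\sum_\Sigma P_k(\Sigma)=\int k^2d\mu+O(\epsilon^\kappa\mathcal S(k)^2).\tag{6.4}$$

For $\Sigma\in\mathcal G(\Omega_1)$, statement (C) gives $\mathcal H_\sigma(\mathrm{Op}(a)^2)=k(h\lambda_\sigma)^2+O(h^{1/2})$. Taking $k=1$ on $\Omega_1$ shows that $\mathcal H_\sigma\ne0$. Then (6.2) gives
$$P_k(\Sigma)=\mathcal L_\tau(\Sigma)\bigl(k(h\lambda_\sigma)^2+O(h^{1/2})\bigr)\qquad(\Sigma\in\mathcal G(\Omega_1)).\tag{6.5}$$

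Now suppose that $k$ is supported in a fixed compact subset of $\Omega_1$. Fix $b_1\in C_c^\infty(\mathcal W)$ equal to $1$ on the image of $\operatorname{supp}a$ in $\mathfrak h^*$. Restriction to $[\mathbf H]$ is $H$-equivariant, so (2.2) gives
$$\mathsf R(\mathrm{Op}(a))=\mathrm{Op}(b_1)\,\mathsf R(\mathrm{Op}(a))+\mathsf R(\mathsf O(h\mathcal S(k))).$$
By Lemma 6.2 and (6.3), $\mathrm{Op}(b_1)$ has norm $O(h)$ on every $\Sigma\notin\mathcal G(\Omega_1)$. Using (6.1), we obtain
$$h^d\sum_{\Sigma\notin\mathcal G(\Omega_1)}P_k(\Sigma)\ll h^2\mathcal S(k)^2.\tag{6.6}$$

The rest of the proof uses only (6.4)–(6.6) and positivity. First take a fixed $k$ equal to $1$ on $\Omega_1$. Then (6.4) and (6.5) give
$$\sum_{\Sigma\in\mathcal G(\Omega_1)}\mathcal L_\tau(\Sigma)\ll h^{-d}.$$
Next take $k_\pm$ with $k_-^2\le\mathbf 1_\Omega\le k_+^2$, agreeing with $\mathbf 1_\Omega$ outside the $\epsilon^\eta$-neighborhood of $\partial\Omega$. The three properties and the preceding bound give
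$$h^d\sum_{\Sigma\in\mathcal G(\Omega_1)}\mathcal L_\tau(\Sigma)\,k_\pm(h\lambda_\sigma)^2=|\Omega|+O\bigl(\epsilon^\eta+\epsilon^{\kappa-2\ell\eta}+h^{1/2}\bigr).$$
The theorem follows on choosing $\eta$ small. ∎

*Proof of Theorem 1.1.* Take $\tau=\bigotimes_{v\in R'}\tau_v$. For finite $v$, let $\tau_v$ be the projector onto a unit vector of $\sigma_v\subset\Pi_v$. For archimedean $v$, let $\tau_v=\mathrm{Id}/\dim\Pi_v$. Put
$$f_v(s)=\operatorname{tr}(\Pi_v(s^{-1})\tau_v)\qquad(s\in\mathbf H(F_v)).$$
This is a smooth compactly supported function with $f_v(1)=1$.

By Schur orthogonality, $f_v$ acts as a positive operator on every irreducible unitary representation. It acts by zero unless the representation is allowed at $v$ in the definition of $\mathcal F_h$. On an allowed $\Sigma_v$, its trace is $\mathcal H_{\Sigma_v}(\tau_v)$. This is a positive constant $c_v$ independent of $\Sigma_v$, where at archimedean places we use multiplicity one.

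Put $c_0=\prod c_v$. Then $\mathcal L_\tau(\Sigma)=c_0\mathcal L(\Pi,\Sigma)$ on $\mathcal F_h$. By equivariance of restriction, $\mathcal L_\tau$ vanishes on the rest of $\mathcal G(\Omega)$. Theorem 6.1 therefore gives
$$c_0\sum_{\Sigma\in\mathcal F_h}\mathcal L(\Pi,\Sigma)=h^{-d}\bigl(|\Omega|+O(\epsilon^\kappa)\bigr).$$
It remains to prove the Weyl law
$$c_0\,\#\mathcal F_h=2h^{-d}\bigl(|\Omega|+O(\epsilon^\kappa)\bigr).\tag{6.7}$$

Let $f'$ be the product of the $f_v$ with the indicator functions of the hyperspecial subgroups outside $R$. Let $\varrho$ be the representation of $H$ on $L^2([\mathbf H])$, and let $f$ be supported where $hY$ is small. The diagonal kernel of $\varrho_h(f)\otimes f'$ is a sum over $\mathbf H(F)$. Since $[\mathbf H]$ is compact, only the identity contributes. Hence
$$\operatorname{tr}(\varrho_h(f)\otimes f')=2h^{-\dim H}f(0).\tag{6.8}$$

Keep the notation of the preceding proof. Fix a smooth real function $b_0$ on $\bigcup_{\mu\in\Omega_2}\mathcal O_\mu$, with support proper over $\Omega_2$, such that $\int_{\mathcal O_\mu}b_0^2\,d\omega=1$ for all $\mu$. Put
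$$b=b_0\cdot k([\,\cdot\,]),\qquad P_k(\Sigma)=\tfrac12h^{d_H}\operatorname{tr}\bigl(\mathrm{Op}(b)^2\otimes f'\mid\Sigma\bigr)\ge0 .$$
These numbers satisfy (6.4)–(6.6), with $\frac12c_0\mathbf 1_{\{\Sigma\text{ is allowed away from }\mathfrak q\}}$ in place of $\mathcal L_\tau(\Sigma)$:

- Property (6.4) follows from (2.2), (6.8), (B) and $d+d_H=\dim H$.
- Property (6.5) follows from (2.2), (2.5) and (2.6) for $H$, when $\eta$ is small.
- For (6.6), fix $b_1\in C_c^\infty(\mathcal W)$ equal to $1$ on $\operatorname{supp}b$, and write $\mathrm{Op}(b)=\mathrm{Op}(b_1)\mathrm{Op}(b)+\mathsf O(h\mathcal S(k))$. Then argue as before, using (6.8) in place of (6.1).

The last paragraph of the preceding proof now gives (6.7). ∎

*Proof of Theorem 1.3.* Put $h=1/T$. Let $\tau$ be the normalized projector onto the span of the translates of $w$ under the compact archimedean groups. Then $\mathcal H_{\Sigma_{R'}}(\tau)\gg1$, so it suffices to bound $\mathcal L_\tau(\Sigma)$.

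For small $\epsilon$, the pair $(h\lambda_\pi,h\lambda_\sigma)$ lies in a fixed compact set of stable pairs. By (A), the set $h\mathcal O_{\pi,\sigma}$ is the whole fiber over this pair, and it contains a point $\xi$ in a fixed compact set of stable elements. Let $a$ be a real bump function of height one and radius $\rho=\epsilon^\eta$ at $\xi$. For small $\eta$, statement (C) gives
$$\mathcal H_\sigma(\mathrm{Op}(a)^2)\gg\rho^{\dim H}.$$
On the other hand, (6.1), (6.2) and Corollary 5.2 give
$$\mathcal L_\tau(\Sigma)\,\mathcal H_\sigma(\mathrm{Op}(a)^2)\le\int_{[\mathbf H]}[\mathrm{Op}(a)^2]\ll T^d\bigl(\rho^{2d}+\epsilon^\kappa\rho^{-2\ell}\bigr)\ll T^d\rho^{2d}.$$
Since $2d-\dim H=\dim\mathfrak c_H\ge1$, we conclude that $\mathcal L_\tau(\Sigma)\ll T^d\epsilon^\eta$. ∎
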